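\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bU}{\overline{U}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\title[The sharp waist of three-manifolds]{The sharp waist of three-manifolds with positive scalar curvature}
\author{Claude}
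\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every complete orientable three-manifold with scalar curvature at least $6$ maps to a graph with fibers of area at most $4\pi+\eps$. This is the sharp form of the area bound in Gromov's waist conjecture in dimension three. The proof adapts Stryker's localization of min-max minimal hypersurfaces to min-max spheres in covering spaces.
\end{abstract}

\maketitle

\section{Introduction}

A three-manifold with uniformly positive scalar curvature looks one-dimensional at large scales. Gromov's conjectures on widths and waists (see \cite{Gr}) make this quantitative: such a manifold should admit a map to a graph whose fibers have diameter and area bounded in terms of the curvature bound alone. Maps of this kind are now known to exist, but the known bounds are far from optimal.

For the area there is a natural candidate for the best constant. If we normalize the scalar curvature by $R\geq 6$, the candidate is $4\pi$, the area of an equator in the unit sphere. In this paper we prove that $4\pi$ is correct for all complete orientable three-manifolds, compact or not.

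\subsection{Previous work}
Three groups of results are closest to ours. In each of them $R\geq 6$.
\begin{itemize}
\item \cite{MN12}: A three-sphere with positive Ricci curvature can be swept out by surfaces of area at most $4\pi$. Without the Ricci condition the areas in a sweepout can be forced to be arbitrarily large \cite{Mo}, so in general the target must be a graph and not an interval.
\item \cite{So18, KLS}: Every closed three-manifold contains an embedded minimal surface of area at most $4\pi$ \cite{So18}. The same bound holds for a minimal Heegaard surface in spherical space forms other than $S^3$ and $\mathbb{RP}^3$ \cite{KLS}. These results bound one surface, and not a slicing of the whole manifold.
\item \cite{LM, LW}: Liokumovich and Maximo constructed singular foliations of closed three-manifolds by surfaces of bounded area, diameter and genus. Liokumovich and Wang bounded area and diameter in the complete non-compact case. The area constants in both papers are larger than $4\pi$.
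\end{itemize}
Two obstacles stand between these results and the sharp constant.
\begin{itemize}
\item Hersch's argument bounds the area of an index one sphere by $4\pi$, but for an index one surface of odd genus it gives only $16\pi/3$.
\item On a non-compact manifold, min-max has to be run in a compact piece with an artificial boundary. The resulting surface may sit near that boundary, where there is no curvature bound.
\end{itemize}

\subsection{The sharp waist inequality}

\begin{theorem}\label{thm:main}
Let $(M^3,g)$ be a complete orientable manifold with $R\geq 6$. For every $\eps>0$ there are a locally finite graph $G$ and a proper continuous map $f:M\to G$ such that
\[ \cH^2(f^{-1}(y))\leq 4\pi+\eps\qquad\text{for all } y\in G. \]
\end{theorem}

No assumption is made on the topology of $M$ beyond orientability, or on its geometry at infinity. By scaling, the condition $R\geq\Lambda>0$ gives the constant $24\pi/\Lambda$. The constant cannot be improved, since every continuous map from the unit three-sphere to a graph has a fiber of area at least $4\pi$ (Proposition \ref{prop:sharp}).

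\subsection{Localization}
Our main tool is the method that Stryker \cite{St} introduced to control the location of min-max hypersurfaces. An unstable two-sided minimal surface has a neighborhood whose complement is strictly mean convex. So if min-max returns a surface in the wrong place, one can delete that neighborhood and start again in what is left. In a bumpy metric, with an area bound, this can happen only finitely many times.

We use this method twice, first for Almgren--Pitts surfaces and then for Simon--Smith spheres in a finite cover. The first use overcomes the second obstacle above. The second use replaces a surface of unknown genus by an immersed sphere, which overcomes the first.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
We perturb the metric and cut $M$ along a maximal disjoint family of stable minimal surfaces. These have area at most $4\pi/3$, and it is enough to slice each remaining piece $U$. As $U$ contains no stable surface, mean curvature flow from a mean convex surface sweeps out everything on its inner side, with decreasing area. This decomposition follows \cite{So23a, LM}. What we need is a starting surface of small area.

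Stryker's method gives a dichotomy. Either $U$ contains an unstable minimal surface $\Sigma$, or every compact subset of $U$ lies on the inner side of a mean convex sphere of area about $4\pi/3$. In the second case we slice $U$ by fibers that cost at most three such spheres.

In the first case we pass to a finite cover and restart the Simon--Smith construction until it returns an index one sphere that meets the lift of $\Sigma$. This sphere has area at most $4\pi$. Its projection to $U$ may cross itself. However, the complement of the projection has a two-coloring in which each color is mean convex and has boundary area at most $4\pi$, and we run the flow in each color. The idea of sweeping out from a projected sphere is due to Song \cite{So18}.

\section{Setup and Notation}\label{sec:setup}

All three-manifolds are smooth and orientable, and $M$ is connected. We write $|F|=\cH^2(F)$, and $P(E;O)$ for the perimeter of $E$ in an open set $O$. Mean curvature is taken with respect to the outward normal, so that Euclidean balls are strictly mean convex.

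\begin{definition}[Domains]
A \emph{domain} in a three-manifold $X$ is a closed subset $D$ that is a smooth three-dimensional submanifold, such that each component of $\partial D$ is compact and either is a component of $\partial X$ or lies in $\Int X$. The components of the second kind form the \emph{frontier} of $D$. To \emph{cut} $X$ along disjoint closed surfaces is to take the metric completion of their complement.
\end{definition}

\begin{definition}[Slicings]
A \emph{slicing} of $X$ is a proper continuous map to a locally finite graph such that each component of $\partial X$ is the full preimage of a vertex. Its \emph{area} is the supremum of the areas of its fibers.
\end{definition}

\begin{remark}\label{rem:glue}
We build slicings in two ways.

(1) Suppose $X$ is cut along a locally finite family of closed surfaces, and each piece has a slicing of area at most $A$. Identifying the corresponding vertices gives a slicing of $X$ of area at most $A$.

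(2) Suppose $X$ is compact and $f:X\to[0,\infty]$ is continuous, with $\partial X=f^{-1}(\{0,\infty\})$ and all fibers of area at most $A$. For small $t_0$ and large $t_1$, the sets $\{f\leq t_0\}$ and $\{f\geq t_1\}$ lie in disjoint collars of the boundary components. Replacing $[0,t_0]$ and $[t_1,\infty]$ by one edge for each component gives a slicing of area at most $A$.
\end{remark}

\begin{definition}[Stable surfaces]
A \emph{stable surface} is a connected closed embedded minimal surface whose two-sided cover is stable. A metric is \emph{bumpy} if no closed immersed minimal surface has a nonzero Jacobi field.
\end{definition}

A compact manifold with a bumpy metric contains only finitely many stable surfaces below any area bound, by the curvature estimate for stable surfaces (see \cite{Sh}).

\begin{definition}[Slabs and collars]
Let $F$ be a connected closed two-sided minimal surface with first Jacobi eigenfunction $\varphi>0$, and put $F_t=\exp(t\varphi\nu)$. If $F$ is unstable and $\delta$ is small, then $\bigcup_{|t|<\delta}F_t$ is called a \emph{slab}. Its complement has strictly mean convex frontier. If $F$ is strictly stable, the mean curvature vector of $F_t$ points towards $F$ for small $t\neq0$.

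A compact manifold $N$ is \emph{admissible} if each boundary component is strictly mean convex or is a strictly stable minimal surface. We write $N^+$ for $N$ with a thin collar of surfaces $F_t$ attached outside each minimal component. Then $\partial N^+$ is strictly mean convex. By the maximum principle, a connected closed minimal surface in $N^+$ lies in $\Int N$ or covers a component of $\partial N$.
\end{definition}

\subsection{Results from the literature}
Let $F$ be a connected closed two-sided immersed surface with Gauss curvature $K$. We say that $F$ is \emph{$\kappa$-positive} in a set if $\int|\nabla\phi|^2+K\phi^2\geq\kappa\int\phi^2$ for all $\phi$ supported in that set. The Gauss equation reads
\begin{equation}\label{eq:gauss}
\Ric(\nu,\nu)+|A|^2=\tfrac12\left(R+|A|^2+H^2\right)-K.
\end{equation}
So a minimal surface is $3$-positive wherever it is stable and $R\geq6$.

\begin{lemma}\label{lem:est}
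\begin{enumerate}
\item If $F$ is $\kappa$-positive and $\kappa>0$, then $F$ is a sphere and $|F|\leq4\pi/\kappa$.
\item If $F$ is a minimal sphere of index at most one and $R\geq6$ along $F$, then $|F|\leq4\pi$.
\item Let $x\in F$. Suppose that $F$ is $2$-positive in $B_{10}(x)$, or that $F$ is minimal of index at most one and $R\geq6$ on $B_{10}(x)$. Then $F\subset B_{10}(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), take $\phi=1$. For (2), Hersch's argument (see \cite[Appendix A]{MN12}) gives $\int\Ric(\nu,\nu)+|A|^2\leq8\pi$, and then \eqref{eq:gauss} gives $3|F|\leq12\pi$.

For (3) we use the radius estimate of Schoen and Yau \cite{SY}: if $F$ is $2$-positive in an intrinsic ball of radius $3>2\pi/\sqrt6$, then $F$ is contained in that ball. This settles the first case. In the second case, suppose $y\in F$ has intrinsic distance $6$ from $x$. The intrinsic balls of radius $3$ about $x$ and $y$ are disjoint, so one of them is stable. This contradicts the radius estimate.
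\end{proof}

\begin{theorem}[White {\cite[\S3, Theorems 1.1 and 11.1]{Wh00}}]\label{thm:white}
Let $N$ be a compact three-manifold with strictly mean convex boundary. Let $K_t$ be the level set flow of $K_0=N$, and let $K_\infty=\bigcap_t K_t$.
\begin{enumerate}
\item There is a continuous $u:N\to[0,\infty]$ with $K_t=\{u\geq t\}$ and $\partial K_t=\{u=t\}$. The perimeter measure of $K_t$ is the restriction of $\cH^2$ to $\partial K_t$.
\item If $K_t\subset E\subset N$, then the perimeter of $K_t$ is at most that of $E$.
\item As $t\to\infty$, the surfaces $\partial K_t$ converge smoothly, with one or two sheets, to a finite and possibly empty union of disjoint stable surfaces.
\end{enumerate}
\end{theorem}

By the avoidance principle, distinct components of $\partial N$ sweep out disjoint regions, and $K_\infty$ contains every closed immersed minimal surface. The limits in (3) are stable in our sense, because an unstable two-sided cover would give a slab that the flow cannot enter.

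\begin{lemma}\label{lem:minimize}
Let $N$ be admissible.
\begin{enumerate}
\item If a closed oriented immersed surface has nonzero intersection number with a loop $\alpha\subset\Int N$, then some stable surface in $\Int N$ meets $\alpha$.
\item Suppose $N$ contains no projective plane. Let $\alpha\subset N^+$ be a loop, or an arc with endpoints on $\partial N^+$. If an embedded sphere $S\subset\Int N$ has odd intersection number with $\alpha$, then some stable sphere $S'\subset N$ with $|S'|\leq|S|$ meets $\alpha$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), minimize area in the integral homology class in $N^+$. For (2), minimize in the isotopy class of $S$ in $N^+$. By Meeks, Simon and Yau \cite[Theorem 1, Remark 3.27 and \S6]{MSY}, the limit is a sum of stable spheres that is homologous to $S$ modulo $2$.
\end{proof}

\begin{lemma}\label{lem:minmax}
\begin{enumerate}
\item Let $N$ be compact and connected, with a bumpy metric and with strictly stable minimal boundary (possibly empty). Then $\Int N$ contains a connected closed embedded two-sided minimal surface of index one.
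\item Every Riemannian three-sphere contains an embedded minimal sphere of index at most one, whose area is at most the largest area in any sweepout by spheres.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) is the Simon--Smith theorem \cite{Sm, CDL, DLP} with the index bound of \cite{MN16}.

For (1) we use \cite[Lemma 3.3]{St}, which rests on Zhou's multiplicity one theorem \cite{Zh}. In a bumpy compact manifold with strictly mean convex boundary, it produces a two-sided closed embedded minimal surface of index one from any one-parameter homotopy class whose width exceeds the areas of its two ends. We apply it in $N^+$ to a path from a small ball to $N$, or to the complement of a small ball if $\partial N=\varnothing$. The width exceeds the areas of the ends by the isoperimetric inequality, and because $N$ is a strict local minimizer of perimeter in the $L^1$ topology \cite{MR}. The unstable component of the resulting surface lies in $\Int N$.
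\end{proof}

\subsection{Cores}\label{sec:cores}
Let $(M,g)$ be as in Theorem \ref{thm:main}. Then $M$ is a possibly infinite connected sum of spherical space forms and copies of $S^2\times S^1$. This follows from \cite{GL} and Perelman's work in the closed case, and is proved in \cite{Wa} in general (see also \cite{Gr}). Hence $M$ is exhausted by compact connected domains $X_j$, with $X_{j-1}\subset\Int X_j$, that are bounded by spheres and have virtually free fundamental group. If $M$ is closed we take $X_j=M$.

Choose a smooth function $\psi_j\geq1$ on $X_j$, equal to $1$ on $X_{j-1}$, such that $\partial X_j$ is strictly mean convex for $g_j=\psi_jg$. This condition is open in $g$. By White's theorem \cite{Wh17}, the metrics $g$ for which every $g_j$ is bumpy are residual in the strong $C^\infty$ topology. A small perturbation and a rescaling change all areas by a factor close to one. So from now on we assume:
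\[ R_g\geq6,\quad\text{and each } (X_j,g_j) \text{ is bumpy with strictly mean convex boundary.} \]

By Lemma \ref{lem:est}, the two-sided cover of a stable surface in $M$ is a sphere of area at most $4\pi/3$ and bounded diameter. So the stable surfaces form a locally finite family. Fix a maximal disjoint subfamily $\cS$.

\begin{definition}[Core]
A \emph{core} is a component $U$ of $M\setminus\bigcup\cS$. We write $\bU$ for its metric completion.
\end{definition}

The components of $\partial\bU$ are strictly stable spheres, and \emph{$U$ contains no stable surface}. We fix a core $U$ until \S\ref{sec:proof}.

\begin{lemma}\label{lem:sep}
Every closed oriented immersed surface in $U$ has zero intersection number with every loop in $U$.
\end{lemma}
\begin{proof}
Suppose not. Take a compact domain in $\bU$ that contains the surface and the $20$-neighborhood of the loop. Change the metric near its frontier to make it admissible. Lemma \ref{lem:minimize}(1) gives a stable surface that meets the loop. By Lemma \ref{lem:est}(3) it lies where the metric is $g$, so it is a stable surface in $U$. This is a contradiction.
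\end{proof}

\section{Slicing a Core from a Given Surface}

\subsection{Mean convex surfaces}

\begin{lemma}\label{lem:flow}
Let $C\subset\bU$ be a domain whose frontier $\Gamma$ is compact, nonempty and strictly mean convex. Let $Q\subset C$ be compact.
\begin{enumerate}
\item The set $C\cap U$ contains no closed immersed minimal surface.
\item There is a compact domain $W\subset C$, containing a neighborhood of $Q\cup\Gamma$ in $C$ and with frontier $\Gamma\sqcup T$, that has the following property. Let $X$ be a domain in $W$, put $\Gamma_X=\partial X\setminus(T\cup\partial\bU)$, and suppose $\Gamma_X\subset Q\cup\Gamma$. Then $|T\cap X|\leq|\Gamma_X|$, and for every $\eps>0$ the domain $X$ has a slicing of area at most $|\Gamma_X|+\eps$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a compact domain $Q_1\subset C$ that is a neighborhood of $Q\cup\Gamma$ in $C$, with every component meeting $\Gamma$. Choose a compact domain $N\subset C$ containing the $20$-neighborhood of $Q_1$ in $C$. Enlarge the metric in a thin collar of the frontier of $N$ in $C$, so that $N$ becomes admissible. We compute areas in this metric. It is at least $g$ and equals $g$ near $Q_1$, so it is enough to prove the bounds for it.

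Apply Theorem \ref{thm:white} to $N^+$. Let $O$ be the region swept out by $\Gamma$, which is disjoint from $\partial\bU$. Its completion $\widehat W$ has boundary $\Gamma\sqcup B$, where $B$ consists of two-sided covers of stable surfaces, and $u=\infty$ on $B$. By Lemma \ref{lem:est}(3), a component of $B$ that meets $Q_1$ is stable for $g$. It is therefore a component of $\partial\bU$. Hence $O\supset Q_1\setminus\partial\bU$. Since $O$ contains no closed minimal surface and $Q$ was arbitrary, (1) follows.

Call a component of $B$ \emph{artificial} if it does not lie in $\partial\bU$. Choose $t_1$ so large that $\{u\geq t_1\}\subset\widehat W$ is a disjoint union of smoothly foliated collars of the components of $B$, with the artificial collars disjoint from $Q_1$. Let $W$ be $\widehat W$ with the part $\{u>t_1+1\}$ of each artificial collar removed. Then $W$ is a domain in $C$, and $T$ is part of a level set of $u$.

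Let $X$ be as in (2), and let $\widehat X\subset\widehat W$ be obtained by restoring the removed collars adjacent to $X$. Let $d$ be the distance to $\Gamma_X$ in $\widehat X$, and put $X_s=\{d\geq s\}$ and $\Gamma_s=\{d=s\}$. Choose $\delta$ so small that, for $0<s<\delta$, the surface $\Gamma_s$ is smooth, lies in $Q_1\cap U$, and has area at most $|\Gamma_X|+\eps$.

For $\tau>0$, Theorem \ref{thm:white}(2) gives $P(K_\tau;O)\leq P(K_\tau\cup X_s;O)$. By submodularity of the perimeter, $P(K_\tau\cap X_s;O)\leq P(X_s;O)=|\Gamma_s|$. In particular
\[ |\partial K_\tau\cap\Int X_s|+|\Gamma_s\cap\Int K_\tau|\leq|\Gamma_s|. \]
Let $\tau\uparrow t$. Since $K_t\subset\Int K_\tau$ and $K_\tau\to K_t$ in $L^1$, lower semicontinuity gives
\begin{equation}\label{eq:cut}
|\partial K_t\cap\Int X_s|+|\Gamma_s\cap K_t|\leq|\Gamma_s|.
\end{equation}
Letting $s\to0$ shows that $|T\cap X|\leq|\Gamma_X|$. Letting also $t\to\infty$ shows that $|B\cap\widehat X|\leq|\Gamma_X|$.

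Put $v=d/(\delta-d)$ where $d<\delta$, and $v=\infty$ elsewhere. Let $f=\min(u,v)$ on $\widehat X$. Then $f^{-1}(0)=\Gamma_X$ and $f^{-1}(\infty)=B\cap\widehat X$. For $0<t<\infty$ and $t=s/(\delta-s)$, the fiber $f^{-1}(t)$ lies in the union of the two sets on the left of \eqref{eq:cut}. So all fibers have area at most $|\Gamma_X|+\eps$. Apply Remark \ref{rem:glue}(2), branching at the level $t_1$, and shorten the edges of the artificial collars at the level $t_1+1$. This gives the slicing of $X$.
\end{proof}

\begin{corollary}\label{cor:flow}
For every $\eps>0$, the domain $C$ has a slicing of area at most $|\Gamma|+\eps$.
\end{corollary}
\begin{proof}
Use Lemma \ref{lem:flow} to build an exhaustion $W_1\subset W_2\subset\cdots$ of $C$, where the set $Q$ used for $W_{j+1}$ contains $W_j$. Let $\Gamma\sqcup T_j$ be the frontier of $W_j$. Taking $X=W_1$ gives $|T_1|\leq|\Gamma|$ and a slicing of $W_1$ of area at most $|\Gamma|+\eps$. If $X$ is the closure of $W_{j+1}\setminus W_j$, then $\Gamma_X=T_j$. So $|T_{j+1}|\leq|T_j|$, and $X$ has a slicing of area at most $|T_j|+\eps\leq|\Gamma|+\eps$. Now use Remark \ref{rem:glue}(1).
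\end{proof}

\subsection{Immersed spheres}

\begin{proposition}\label{prop:immersed}
Let $\iota:S^2\to U$ be an unstable minimal immersion of area $a$. For every $\eps>0$, the manifold $\bU$ has a slicing of area at most $a+\eps$.
\end{proposition}
\begin{proof}
Let $Y=\iota(S^2)$. By Lemma \ref{lem:sep}, the parity of the intersection number of $\iota$ with paths from a base point divides $\bU\setminus Y$ into two open sets $P_+$ and $P_-$.

\emph{Step 1: a defining function.} Let $\varphi>0$ be the first Jacobi eigenfunction, and put $\Psi(x,t)=\exp_{\iota(x)}(t\varphi(x)\nu(x))$. For small $\delta$, this is a local diffeomorphism from $S^2\times[-\delta,\delta]$ into $U$, and we pull back the metric. Instability implies that the trace of $\nabla^2|t|$ along a level set of $t$ is at most $-c|t|$, with $c>0$. Hence, for any $2$-plane $\Pi$,
\[ \tr_\Pi\nabla^2|t|\leq-c|t|+C\theta,\qquad\theta=|\nabla^\Pi t|. \]
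For a large fixed $m$ it follows that
\[ \tr_\Pi\nabla^2|t|^{-m}\geq m|t|^{-m}\Big((m+1)\frac{\theta^2}{t^2}-C\frac{\theta}{|t|}+c\Big)\geq\frac{cm}{2}|t|^{-m}. \]
Let $\zeta\geq0$ be a cutoff supported in $(-\delta,\delta)$ and equal to $1$ near $0$. Define
\[ w(y)=\sum_{\Psi(x,t)=y}\zeta(t)|t|^{-m}. \]
The number of terms is bounded. So $w$ is smooth on $\bU\setminus Y$ and tends to $\infty$ exactly at $Y$. Each term has $\tr_\Pi\nabla^2$ bounded below, and where $w$ is large some term has $\tr_\Pi\nabla^2$ large. We can therefore choose a regular value $\lambda_0>0$ such that
\begin{equation}\label{eq:2convex}
\tr_\Pi\nabla^2w>0\quad\text{for all $2$-planes }\Pi\text{ at points where }w\geq\lambda_0.
\end{equation}

\emph{Step 2: the area of each color.} Put $O_t=\Psi(S^2\times(-t,t))$. We claim that
\begin{equation}\label{eq:color}
\limsup_{t\to0}|P_\pm\cap\partial O_t|\leq a.
\end{equation}
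Let $Y'$ be the set of points of $Y$ near which all sheets of $\iota$ coincide. Distinct minimal sheets meet in a null set, so $\iota^{-1}(Y')$ is open and has full measure. If $k$ is the number of sheets, then $\int_{Y'}k\,d\cH^2=a$.

At a point of $Y'$, at most $k$ of the two sides of $Y$ lie in $P_+$. This is clear if $k\geq2$, and if $k=1$ the two sides have different colors. Over a compact subset of $Y'$, the set $\partial O_t$ consists of one Lipschitz graph on each side, and the Lipschitz constants tend to zero. The rest of $\partial O_t$ has area at most $o(1)$ plus twice the area of the rest of $S^2$. Exhausting $Y'$ proves \eqref{eq:color} for $P_+$, and the same argument applies to $P_-$.

\emph{Step 3: the area of the level sets.} Let $V=\nabla w/\sqrt{|\nabla w|^2+\sigma^2}$. By \eqref{eq:2convex}, on $\{w\geq\lambda_0\}$ we have
\[ \operatorname{div}V=\frac{\sigma^2\Delta w+|\nabla w|^2\tr_{(\nabla w)^\perp}\nabla^2w}{(|\nabla w|^2+\sigma^2)^{3/2}}>0. \]
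Let $\lambda\geq\lambda_0$ be a regular value. Apply the divergence theorem on $(P_\pm\cap\{w>\lambda\})\setminus O_t$, then let $\sigma\to0$ and $t\to0$. By \eqref{eq:color},
\begin{equation}\label{eq:level}
|P_\pm\cap\{w=\lambda\}|\leq a.
\end{equation}
This also holds for critical values. The regular part of a critical level is a smooth limit of parts of regular levels. The critical set is $\cH^2$-null, because \eqref{eq:2convex} gives $\nabla^2w$ rank at least two, so that the critical set lies locally in a curve.

\emph{Step 4: conclusion.} On the compact domain $Y\cup\{w\geq\lambda_0\}$, consider the continuous function equal to $\pm1/w$ on $P_\pm$ and to $0$ on $Y$. Its fibers have area at most $a$, so Remark \ref{rem:glue}(2) gives a slicing of area at most $a$. Each of the domains $P_\pm\cap\{w\leq\lambda_0\}$ is empty or has strictly mean convex frontier of area at most $a$, by \eqref{eq:2convex} and \eqref{eq:level}. We slice them by Corollary \ref{cor:flow} and glue.
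\end{proof}

\section{Localization in a Core}

\begin{definition}[Truncation]
Let $Q\subset\bU$ be compact and connected, with $Q\cap U\neq\varnothing$. Choose $j$ so that $X_{j-1}$ contains the $40$-neighborhood of the image of $Q$ in $M$. Cut $(X_j,g_j)$ along the members of $\cS$ that meet the $20$-neighborhood of that image. The component $N$ containing $Q$ is a \emph{truncation} for $Q$.
\end{definition}

A truncation is admissible and bumpy, is bounded by spheres, and has virtually free fundamental group. The $20$-neighborhoods of $Q$ in $N$ and in $\bU$ are the same. By Lemma \ref{lem:est}(3):
\begin{itemize}
\item[($*$)] a connected closed two-sided immersed minimal surface in $\Int N$ that has index at most one and meets $Q$ is a $g$-minimal surface in $U$.
\end{itemize}

\subsection{Localization of min-max surfaces}
The next proof follows Stryker's cut-and-restart argument. We obtain the area bound that makes it terminate from a $\mu$-bubble problem (see \cite{Gr, CL}). Constrained minimization is used in a similar way in \cite{So23b}.

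\begin{proposition}\label{prop:dichotomy}
Suppose $U$ contains no unstable two-sided closed embedded minimal surface. Let $Q\subset\bU$ be compact and let $\eps>0$. Then some domain $C\subset\bU$ contains a neighborhood of $Q$ and has as its frontier a strictly mean convex sphere of area at most $4\pi/3+\eps$.
\end{proposition}
\begin{proof}
We may assume that $Q$ is a connected compact domain. Choose $\kappa\in(0,1)$ with $4\pi/(3-\kappa)\leq4\pi/3+\eps$. There are $L>0$ and a smooth nonincreasing function $\eta:(0,\infty)\to[0,\infty)$ such that
\[ \eta(s)\to\infty\ \text{ as }s\to0,\qquad\{\eta>0\}=(0,L),\qquad|\eta'|\leq\tfrac34\eta^2+\kappa. \]
To see this, solve $\eta'=-\frac34\eta^2-\frac\kappa2$ and smooth the solution where it reaches zero.

Let $N$ be a truncation for the closed $3L$-neighborhood of $Q$. On $N\setminus Q$, choose a smooth function $\rho\geq\frac13\dist(\cdot,Q)$ with $|\nabla\rho|\leq1$ and with $\rho=\frac12\dist(\cdot,Q)$ near $Q$. Choose $s_0>0$ so small that $\eta(2s_0)$ exceeds the absolute mean curvature of the surfaces $\{\rho=s\}$ for $s\leq s_0$. Let $\Omega$ be the component of $Q\cup\{\rho+s_0<L\}$ that contains $Q$. Define $h=\eta(\rho+s_0)$ on $\Omega\setminus Q$ and $h=0$ on $N\setminus\Omega$, and extend $h$ smoothly and positively over $Q$. Outside $Q$ we have
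\begin{equation}\label{eq:h}
|\nabla h|\leq\tfrac34h^2+\kappa.
\end{equation}

\emph{Step 1: minimization.} Let $W\subset N$ be a connected admissible domain that contains $\Omega$. Attach collars to those minimal components of $\partial N$ that lie in $W$, and extend $h\geq0$ to the collars. Consider sets $E$ in this enlargement of $W$ that contain $Q$ and the collars. We minimize
\[ P(E)-\int_{E\cap W}h, \]
where the outer boundary of the collars is not counted in $P(E)$.

All the obstacles are barriers. The surfaces $\{\rho=s\}$ with $s\leq s_0$ have $H<h$. The minimal components of $\partial N$ have $H=0\leq h$. The other components of $\partial W$ have $H\geq0=h$. By standard regularity theory and the strong maximum principle, a minimizer $E$ has smooth boundary with $H=h$. Each component of $\partial E$ either is a minimal component of $\partial W$, or is disjoint from the obstacles and satisfies
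\begin{equation}\label{eq:stab}
\int|\nabla\phi|^2\geq\int\big(\Ric(\nu,\nu)+|A|^2+\partial_\nu h\big)\phi^2.
\end{equation}
Comparison with the union of $Q$ and the collars gives
\[ |\partial E|\leq\Lambda:=|\partial Q|+|\partial N|+\int_Nh. \]
The constant $\Lambda$ does not depend on $W$. There are two cases.

(a) \emph{$\partial E$ meets $\Omega$.} Follow a path in $\Omega$ from $Q$ until it first meets $\partial E$, and let $F$ be the component that it reaches. Then $F$ is not minimal, so \eqref{eq:stab} holds on $F$. By \eqref{eq:gauss}, \eqref{eq:h} and $|A|^2\geq h^2/2$, the surface $F$ is $(3-\kappa)$-positive wherever the metric is $g$. By Lemma \ref{lem:est}, $F$ is a sphere in $U$ of area at most $4\pi/3+\eps$.

By Lemma \ref{lem:sep}, $F$ separates $U$. The path shows that $Q$ lies on the side of $F$ occupied by $E$. The boundary of that side has $H=h\geq0$, and $H$ is not identically zero. A short mean curvature flow makes it strictly mean convex and decreases its area. This proves the proposition in case (a).

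(b) \emph{$\partial E$ does not meet $\Omega$.} Then $\Omega\subset E$ and $\partial E$ is minimal. It is strictly stable, by \eqref{eq:stab} and bumpiness. Let $\cZ$ be the set of connected domains in $N$ that contain $\Omega$, have strictly stable minimal boundary, and have frontier of area at most $\Lambda$. The component of $E\cap W$ containing $\Omega$ belongs to $\cZ$.

\emph{Step 2: cut and restart.} Suppose that case (a) never occurs. Taking $W=N$ shows that $\cZ\neq\varnothing$, and $\cZ$ is finite by bumpiness. Let $Z\in\cZ$ be minimal under inclusion. Lemma \ref{lem:minmax}(1) gives a two-sided index one surface $\Sigma\subset\Int Z$. By ($*$) and our hypothesis, $\Sigma$ is disjoint from $\overline\Omega$. Remove a thin slab around $\Sigma$ from $Z$, and let $W$ be the component that contains $\Omega$. Step 1 now gives an element of $\cZ$ contained in $W\subsetneq Z$. This is a contradiction.
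\end{proof}

\subsection{Localization of min-max spheres}
We first need a min-max sphere that is not a boundary component. Results of this kind are proved in \cite{KLS}. We give a proof of the version we need, using Song's cylindrical extension \cite{So23a}.

\begin{lemma}\label{lem:interior}
Let $N$ be diffeomorphic to $S^3$ minus finitely many open balls with disjoint closures, and suppose $\partial N$ is minimal and strictly stable. Then $\Int N$ contains an embedded minimal sphere of index at most one.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:minmax}(2) we may assume $\partial N\neq\varnothing$. Each boundary sphere $S$ has a collar $S\times[0,\delta]$ on which the metric is
\[ \phi^2dt^2+\omega\,\gamma_t. \]
Here the metrics $\gamma_t$ all have the same area form, and the function $\omega$ satisfies $\omega=1$ and $\partial_t\omega=0$ at $t=0$, and $\partial_t\omega>0$ for $t>0$. The leaf $S\times\{t\}$ has mean curvature $\partial_t\omega/(\phi\omega)$.

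Attach $S\times[-\ell,0]$ with $\omega=1$. Extend $\phi$ and $\gamma_t$ smoothly, keeping the area form, so that $\phi=1$ and $\gamma_t$ is a fixed round metric for $t\leq-1$. Close the cylinder with a rotationally symmetric ball in which $\partial_t\omega>0$. This gives a $C^{1,1}$ metric $h_\infty$ on $S^3$, which is smooth away from $\partial N$.

Replace $\omega$ by smooth functions $\omega_i$ with $\partial_t\omega_i>0$ that agree with $\omega$ for $t\geq1/i$ and near the tips. We can arrange that $\omega_i\to\omega$ in $C^1$, boundedly in $C^2$, and smoothly away from $t=0$. Let $h_i$ be the resulting metrics. Lemma \ref{lem:minmax}(2) gives $h_i$-minimal spheres $\Sigma_i$ of index at most one and uniformly bounded area.

Each ball $\{t\leq\delta\}$ is foliated by strictly mean convex spheres, so $\Sigma_i$ meets the complement $N_\delta$ of the open balls $\{t<\delta\}$. The round cylinders have positive scalar curvature. If $\ell$ is large, a rescaled Lemma \ref{lem:est}(3) therefore shows that $\Sigma_i$ does not meet $\{t\leq-\ell/2\}$ for large $i$.

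The metrics $h_i$ have uniformly bounded curvature, so Gauss--Bonnet bounds $\int_{\Sigma_i}|A|^2$. Thus the mean curvature of $\Sigma_i$ in a fixed smooth metric is bounded in $L^2$. By Allard's compactness theorem, a subsequence converges to an integral varifold $V$, which is stationary for $h_\infty$. By the monotonicity formula, $\Sigma_i\to\spt V$ in the Hausdorff sense. So $\spt V$ is connected and meets $N_\delta$.

Suppose $\spt V$ meets $\{t\leq0\}$ in one of the cylinders, and let $t_*$ be the least value of $t$ that it attains there. The leaf $\{t=t_*\}$ is minimal, $V$ lies on one side of it, and $h_\infty$ is smooth up to the leaf on that side. White's maximum principle \cite[Theorem 4]{Wh10} states that in this situation $V$ is a sum of two varifolds, one supported on the whole leaf and one supported away from it. This contradicts the connectedness of $\spt V$. Hence $\spt V\subset\Int N$, and for large $i$ the sphere $\Sigma_i$ lies where $h_i$ is the original metric.
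\end{proof}

\begin{proposition}\label{prop:sphere}
Suppose $U$ contains an unstable two-sided connected closed embedded minimal surface $\Sigma$. Then there is a minimal immersion $S^2\to U$ of index one.
\end{proposition}
\begin{proof}
Choose $i$ with $\Sigma\subset\Int X_i$, and move $\partial X_i$ slightly to be transverse to $\cS$. The part of $\partial X_i$ in $\bU$ is planar, and $\partial\bU$ consists of spheres. By surgery along innermost disks near $\partial\bU$, we obtain a compact connected domain $D\subset\bU$ with $\Sigma\subset\Int D$ whose frontier $\Theta$ is a union of spheres. Put $\Lambda=|\Theta|$.

Let $N$ be a truncation for $D$, and let $N'\to N$ be a finite cover with free fundamental group. Then $N'$ is admissible and bumpy, and it contains no projective plane. Let $D'$, $\Theta'$ and $\Sigma'$ be the full preimages of $D$, $\Theta$ and $\Sigma$. Each component of $\Theta'$ is a sphere of area at most $\Lambda$.

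By ($*$), a minimal sphere in $\Int N'$ that has index at most one and meets $D'$ projects into $U$. It must also meet $\Sigma'$, by Lemma \ref{lem:flow}(1) applied to the complement of a thin slab around $\Sigma$.

\emph{Step 1: removing distant spheres.} Let $\cT$ be a maximal disjoint family of stable spheres in $\Int N'$ that are disjoint from $D'$ and have area at most $\Lambda$. This family is finite. Cut $N'$ along $\cT$, and let $N_0$ be a component that meets $\Sigma'$. We claim that $\partial N_0$ is minimal, and that every embedded minimal sphere in $\Int N_0$ meets $D'$.

Otherwise, let $S$ be a strictly mean convex component of $\partial N_0$, or a minimal sphere in $\Int N_0$ disjoint from $D'$. Remove from $N_0$ a thin slab around $\Sigma'$. If $S$ is an unstable minimal sphere, also remove a thin slab around $S$. If $S$ is stable, cut along it. The result is admissible.

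In some component $P$ of it there is an arc $\alpha$ from the boundary of the slab around $\Sigma'$ to a boundary sphere coming from $S$, which otherwise avoids $\partial P$. If that sphere is minimal, continue $\alpha$ across its collar in $P^+$. The arc starts in $D'$ and ends outside $D'$. So it has odd intersection number with a component of $\Theta'$, and this component lies in $\Int P$.

Lemma \ref{lem:minimize}(2) gives a stable sphere $S'\subset P$ with $|S'|\leq\Lambda$ that meets $\alpha$. Either $S'$ lies in $\Int P$ or it is the stable sphere $S$. In both cases $S'\subset\Int N_0$. It is disjoint from $\Sigma'$, and hence from $D'$. This contradicts the maximality of $\cT$ and proves the claim.

\emph{Step 2: an unstable sphere.} By Step 1, every stable sphere in $\Int N_0$ projects into $U$, and so has area at most $4\pi/3$. There are thus finitely many. Cut $N_0$ along a maximal disjoint family of them, and let $N_1$ be any component. Its boundary consists of strictly stable spheres, and its interior contains no stable sphere.

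The group $\pi_1(N_1)$ is a subgroup of $\pi_1(N')$, so it is free. If it were nontrivial, then $N_1$ would contain a nonseparating sphere by the prime decomposition theorem. Lemma \ref{lem:minimize}(2), applied to a dual loop, would then give a stable sphere in $\Int N_1$. So $N_1$ is simply connected, and by the Poincar\'e conjecture it is a punctured three-sphere.

Lemma \ref{lem:interior} gives a minimal sphere in $\Int N_1$ of index at most one. It is not stable, so its index is one. By Step 1 it meets $D'$, so it projects to a minimal immersion into $U$ of index one.
\end{proof}

\section{The Waist Inequality}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main}}
We make the reduction of \S\ref{sec:cores}. By Remark \ref{rem:glue}(1), it is enough to show that for each core $U$ the manifold $\bU$ has a slicing of area at most $4\pi+4\eps$.

Suppose first that $U$ contains an unstable two-sided closed embedded minimal surface. Proposition \ref{prop:sphere} gives an immersed minimal sphere of index one in $U$. By Lemma \ref{lem:est}(2) its area is at most $4\pi$. Proposition \ref{prop:immersed} then gives a slicing of area at most $4\pi+\eps$.

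Suppose now that $U$ contains no such surface, and put $a=4\pi/3+\eps$. We construct compact domains $\varnothing=D_0\subset D_1\subset\cdots$ that exhaust $\bU$ and whose frontiers have area at most $2a$.

Given $D_j$, let $Q$ be a compact set containing $D_j$ and the $j$-th member of a fixed exhaustion of $\bU$. Proposition \ref{prop:dichotomy} gives a domain $C$ that contains a neighborhood of $Q$ and has strictly mean convex frontier $\Gamma$ with $|\Gamma|\leq a$. Let $D_{j+1}$ be the domain $W$ of Lemma \ref{lem:flow}, with frontier $\Gamma\sqcup T$. Taking $X=W$ in that lemma gives $|T|\leq|\Gamma|$, so the frontier of $D_{j+1}$ has area at most $2a$.

Now let $X$ be the closure of $D_{j+1}\setminus D_j$. Then $\Gamma_X$ is the union of $\Gamma$ and the frontier of $D_j$. So $X$ has a slicing of area at most
\[ a+2a+\eps=4\pi+4\eps. \]
Gluing these slicings for all $j$ completes the proof.\qed

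\subsection{Sharpness}
The following is the usual median argument for waists.

\begin{proposition}\label{prop:sharp}
Every continuous map from the unit three-sphere to a locally finite graph has a fiber of area at least $4\pi$.
\end{proposition}
\begin{proof}
Lift the map to the universal cover of the graph. This only makes the fibers smaller, so we may assume that the target is a finite tree. There is a point $y$ such that the preimages $O_1,\dots,O_k$ of the branches at $y$ each have at most half of the volume. Let $F$ be the fiber over $y$. We may assume $|F|<\infty$.

The sets $O_i$ are disjoint and open, they cover almost all of $S^3$, and their boundaries lie in $F$. A point lies in the reduced boundary of at most two of them. The isoperimetric profile of $S^3$ is concave and equals $4\pi$ at half of the volume. Hence
\[ 2|F|\geq\sum_iP(O_i)\geq8\pi\sum_i\frac{\operatorname{vol}(O_i)}{\operatorname{vol}(S^3)}=8\pi.\qedhere \]
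\end{proof}

\subsection{Comparison to \cite{LM, LW}}
Theorem \ref{thm:main} replaces the area constants of \cite{LM, LW} by the optimal one, but it controls only area. Those papers also bound the diameter of the fibers, and their fibers are components of level sets of Morse functions. Ours may have large diameter and may be more singular.

We do not treat non-orientable manifolds. We also do not address the equality case, that is, whether every closed manifold with $R\geq6$ other than the unit sphere has a slicing of area strictly less than $4\pi$.

\begin{thebibliography}{MSY}
\bibitem[CL]{CL} O. Chodosh and C. Li, \emph{Generalized soap bubbles and the topology of manifolds with positive scalar curvature}, Ann. of Math. 199 (2024).
\bibitem[CDL]{CDL} T. Colding and C. De Lellis, \emph{The min-max construction of minimal surfaces}, Surveys in Differential Geometry VIII (2003).
\bibitem[DLP]{DLP} C. De Lellis and F. Pellandini, \emph{Genus bounds for minimal surfaces arising from min-max constructions}, J. Reine Angew. Math. 644 (2010).
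\bibitem[Gr]{Gr} M. Gromov, \emph{Four lectures on scalar curvature}, arXiv:1908.10612.
\bibitem[GL]{GL} M. Gromov and H. B. Lawson, \emph{Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES 58 (1983).
\bibitem[KLS]{KLS} D. Ketover, Y. Liokumovich and A. Song, \emph{On the existence of minimal Heegaard surfaces}, arXiv:1911.07161.
\bibitem[LM]{LM} Y. Liokumovich and D. Maximo, \emph{Waist inequality for 3-manifolds with positive scalar curvature}, in Perspectives in Scalar Curvature, World Scientific (2023).
\bibitem[LW]{LW} Y. Liokumovich and Z. Wang, \emph{Foliations of 3-manifolds of positive scalar curvature by surfaces of controlled size}, preprint (2023).
\bibitem[MN12]{MN12} F. C. Marques and A. Neves, \emph{Rigidity of min-max minimal spheres in three-manifolds}, Duke Math. J. 161 (2012).
\bibitem[MN16]{MN16} F. C. Marques and A. Neves, \emph{Morse index and multiplicity of min-max minimal hypersurfaces}, Camb. J. Math. 4 (2016).
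\bibitem[MSY]{MSY} W. Meeks, L. Simon and S.-T. Yau, \emph{Embedded minimal surfaces, exotic spheres, and manifolds with positive Ricci curvature}, Ann. of Math. 116 (1982).
\bibitem[Mo]{Mo} R. Montezuma, \emph{Metrics of positive scalar curvature and unbounded min-max widths}, Calc. Var. Partial Differential Equations 55 (2016).
\bibitem[MR]{MR} F. Morgan and A. Ros, \emph{Stable constant-mean-curvature hypersurfaces are area minimizing in small $L^1$ neighborhoods}, Interfaces Free Bound. 12 (2010).
\bibitem[SY]{SY} R. Schoen and S.-T. Yau, \emph{The existence of a black hole due to condensation of matter}, Comm. Math. Phys. 90 (1983).
\bibitem[Sh]{Sh} B. Sharp, \emph{Compactness of minimal hypersurfaces with bounded index}, J. Differential Geom. 106 (2017).
\bibitem[Sm]{Sm} F. Smith, \emph{On the existence of embedded minimal 2-spheres in the 3-sphere, endowed with an arbitrary Riemannian metric}, Ph.D. thesis, University of Melbourne (1982).
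\bibitem[So18]{So18} A. Song, \emph{Embeddedness of least area minimal hypersurfaces}, J. Differential Geom. 110 (2018).
\bibitem[So23a]{So23a} A. Song, \emph{Existence of infinitely many minimal hypersurfaces in closed manifolds}, Ann. of Math. 197 (2023).
\bibitem[So23b]{So23b} A. Song, \emph{A dichotomy for minimal hypersurfaces in manifolds thick at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).
\bibitem[St]{St} D. Stryker, \emph{Localization of min-max minimal hypersurfaces}, arXiv preprint (2023).
\bibitem[Wa]{Wa} J. Wang, \emph{Topology of 3-manifolds with uniformly positive scalar curvature}, arXiv:2212.14383.
\bibitem[Wh00]{Wh00} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 13 (2000).
\bibitem[Wh10]{Wh10} B. White, \emph{The maximum principle for minimal varieties of arbitrary codimension}, Comm. Anal. Geom. 18 (2010).
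\bibitem[Wh17]{Wh17} B. White, \emph{On the bumpy metrics theorem for minimal submanifolds}, Amer. J. Math. 139 (2017).
\bibitem[Zh]{Zh} X. Zhou, \emph{On the multiplicity one conjecture in min-max theory}, Ann. of Math. 192 (2020).
\end{thebibliography}

\end{document}
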